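# Harmonic maps from compact Riemann surfaces to the two-sphere: the DPW approach via Jenkins–Strebel differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every compact Riemann surface of genus $g\ge2$ admits infinitely many harmonic maps to the round two-sphere of each degree $d$ with $|d|\le g-1$. Together with the theorem of Eells and Wood, this determines, for every conformal structure, which homotopy classes contain a harmonic map. The maps are glued from pieces given by nilpotent DPW potentials.

**Keywords:** harmonic map; nilpotent potential; Iwasawa decomposition; Jenkins–Strebel differential.

**MSC (2020):** 58E20, 53C43, 30F30.

## 1. Introduction

A harmonic map from a compact Riemann surface $M$ of genus $g$ to the round sphere $S^2$ is a critical point of the energy $\frac12\int_M|df|^2$. The energy depends only on the conformal structure of $M$, and homotopy classes are labelled by the degree $d$. The basic existence problem is to decide which classes contain a harmonic map; see [EL, §11].

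By Eells and Wood [EW], a harmonic map with $|d|\ge g$ is $\pm$holomorphic. For $|d|\le g-1$, Lemaire [Le1, Le2] found non-holomorphic harmonic maps on special Riemann surfaces with symmetries. Further examples of degree zero appear in [AJ]. These constructions leave open the case of an arbitrary conformal structure. Minimization does not help in general: in degree one the infimum is not attained when $g\geq 1$, and the low-energy Sacks–Uhlenbeck approximations concentrate at a point [Sh].

In this paper we solve the problem for every conformal structure.

**Theorem 1.1.** *Let $M$ be any compact Riemann surface of genus $g\ge2$, and let $|d|\le g-1$. Then there is a sequence of harmonic maps $M\to S^2$ of degree $d$ whose energies tend to infinity. In particular, infinitely many of them are not $\pm$holomorphic.*

**Corollary 1.2.** *A compact Riemann surface $M$ of genus $g$ admits no harmonic map to $S^2$ of degree $d$ if and only if $g$ is odd, $|d|=g$, and $M$ is a torus or is hyperelliptic.*

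We work with loop groups, as in the approach of Dorfmeister and Wang [DW] to Willmore surfaces. They single out the relevant harmonic maps by a nilpotency condition on the $\lambda^{-1}$-term of a DPW potential [DPW], and they study global questions through this holomorphic datum. We use similar potentials for $SU(2)$, which are familiar from constant mean curvature surfaces.

We cut $M$ into pairs of pants and annuli along closed trajectories of a Jenkins–Strebel differential. On each piece, a small nilpotent potential deforms a rational map of very high degree into a harmonic map. Neighbouring pieces are given opposite orientations, so the high degrees cancel and each pair of pants contributes $\pm\frac12$. The high degrees also supply a small parameter, although $M$ stays fixed.

Several other ideas are borrowed. Solving the monodromy problem by the implicit function theorem follows Traizet [Tr1, Tr2]. Balanced configurations of spheres go back to Kapouleas [Ka], and we match Cauchy data as in Mazzeo and Pacard [MP]. The bilinear form of Section 2.2 is Forni's [Fo].

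Section 2 collects the basic facts and decomposes $M$. In Section 3 we construct harmonic maps on the pieces by loop group methods, and in Section 4 we glue them. The Appendix contains the proofs of two auxiliary results.

## 2. Harmonic maps and quadratic differentials

### 2.1. Harmonic maps and their flux

Identify $\mathbb R^3$ with the traceless Hermitian $2\times2$ matrices. Then $S^2$ consists of those with eigenvalues $\pm1$, and the $(+1)$-eigenline identifies $S^2$ with $\mathbb CP^1$. Orient $\mathbb R^3$ so that the complex structure at $\mathbf c\in S^2$ is $\mathbf c\times{}$. Let $J$ be the complex structure of $M$.

The antilinear part of $df$ is $\bar\partial f=\frac12(df+f\times df\circ J)$. The map $f$ is harmonic if and only if this form is closed. Its *flux* along a closed curve is
$$\operatorname{Fl}(f,\gamma)=-\tfrac12\oint_\gamma\bar\partial f=-\tfrac14\oint_\gamma f\times df\circ J .$$
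It depends only on the homology class of $\gamma$, and $\operatorname{Fl}(-f,\gamma)=\operatorname{Fl}(f,\gamma)$.

### 2.2. Quadratic differentials

From now on $g\ge2$. Let $\mathcal Q=H^0(M,K^2)$, and let $\mathcal Q^\circ$ consist of the differentials with simple zeros. For $\varphi\in\mathcal Q^\circ$, let $\hat M$ be the double cover on which $\omega=\sqrt\varphi$ is defined. An object on $\hat M$ is *odd* if the deck involution changes its sign. The odd holomorphic one-forms are the $p/\omega$ with $p\in\mathcal Q$. Put
$$\|p\|_\varphi^2=\int_M\frac{|p|^2}{|\varphi|},\qquad B_\varphi(p,q)=\int_M\frac{pq}{\varphi^2}\,|\varphi| .$$

**Theorem 2.1.** *On every $M$, the form $B_\varphi$ is nondegenerate for all $\varphi$ in a nonempty open cone in $\mathcal Q^\circ$.*

The proof is in Section 5.1.

### 2.3. Balanced graphs

**Lemma 2.2.** *There are a connected trivalent graph $\Gamma$ with $2g-2$ vertices and no loops, a nonempty open cone $\mathcal L$ of edge lengths $l=(l_e)$, and vectors $\mathbf v_{P,e}(l)\in\mathbb R^3$ for each vertex $P$ and adjacent edge $e$, continuous and homogeneous in $l\in\mathcal L$, such that:*

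1. *$|\mathbf v_{P,e}|=l_e$, and the vectors at the two ends of an edge are opposite.*
2. *The three vectors at a vertex have sum zero and span a plane.*
3. *If vectors $\beta_P\in\mathbb R^3$ satisfy $\beta_{P_1}-\beta_{P_2}\in\mathbb R\mathbf v_{P_1,e}$ for each edge $e=P_1P_2$, then they are all equal.*

*Proof.* For $g=2$, join two vertices by three edges and take the sides of a triangle.

To raise $g$ by one, regard the vectors at one vertex as the sides of a triangle and erect a tetrahedron on it. Replace the vertex by three vertices, one for each new face, joined according to the three new edges. The new lengths vary freely in an open set. The differences of the $\beta_P$ around the new 3-cycle are multiples of three independent vectors and have sum zero. Hence they vanish, and (3) follows by induction. ∎

Choose signs $\varepsilon_P=\pm1$ at the vertices with
$$\sum_P\varepsilon_P=-2d. \tag{2.1}$$
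This is possible because $|d|\le g-1$. Put $h_e=1$ if the ends of $e$ have opposite signs, and $h_e=2$ otherwise.

### 2.4. Jenkins–Strebel differentials

**Proposition 2.3.** *There are Jenkins–Strebel differentials $\varphi_m\in\mathcal Q^\circ$ whose cylinders $C_e$ have heights $h_e$ and define a pants decomposition with dual graph $\Gamma$. Their circumferences $l_e$ and areas $L=\sum h_el_e$ satisfy, as $m\to\infty$:*

1. *$L\to\infty$ and $\hat\varphi_m:=\varphi_m/L\to\varphi_\infty\in\mathcal Q^\circ$, with $B_{\varphi_\infty}$ nondegenerate.*
2. *$l/L\to l^\infty\in\mathcal L$.*
3. *For every $p\in\mathcal Q$ and every $e$, the mean of $p/\hat\varphi_m$ over $C_e$ tends to $\int_M(p/\varphi_\infty)|\varphi_\infty|$.*

*Proof.* We use the following known facts on the space $\mathcal{MF}$ of measured foliations.

- The horizontal foliation defines a homeomorphism $\mathcal Q\to\mathcal{MF}$. A weighted multicurve corresponds to the Jenkins–Strebel differential with those core curves and heights [HM].
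- The intersection number $I$ is continuous [Re]. The intersection numbers with the curves of a pants decomposition take all nonnegative values, and the mapping class group acts minimally on $\mathbb P\mathcal{MF}$ [FLP, Exp. 6].
- The invariant foliations $\mathcal F_\pm$ of a pseudo-Anosov map $\tau$ are uniquely ergodic. If $\varrho$ is the dilatation and $I(\mathcal F_+,\mathcal F_-)=1$, then $\varrho^{-m}\tau^m\gamma\to I(\gamma,\mathcal F_-)\mathcal F_+$ for every simple closed curve $\gamma$ [FLP, Exp. 12].

Take a pants decomposition $(\gamma_e)$ with dual graph $\Gamma$. After conjugating $\tau$, we have $(I(\gamma_e,\mathcal F_-))_e\in\mathcal L$. Choose a mapping class $\tau_0$ such that the differential of $\tau_0\mathcal F_+$ lies in the cone of Theorem 2.1. Let $\varphi_m$ correspond to $\sum h_e\,\tau_0\tau^m\gamma_e$. This gives (1). Since $l_e$ is the intersection number of $\tau_0\tau^m\gamma_e$ with the vertical foliation of $\varphi_m$, we also get (2).

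Let $\rho$ be a weak-$*$ limit in $L^\infty$ of the indicator functions of $C_e$. The horizontal derivative of a test function supported in a small disc away from the zeros has integral zero over $C_e$. In the limit, $\rho$ is therefore constant along the horizontal leaves of $\varphi_\infty$. By unique ergodicity, $\rho$ is the constant $h_el_e^\infty>0$. The densities $(p/\hat\varphi_m)|\hat\varphi_m|$ converge boundedly almost everywhere, and (3) follows. ∎

### 2.5. Pieces and necks

Let $\varphi=\varphi_m$ with $m$ large. The closed trajectories at distance $\frac12$ from the critical graph are called *necks*, and $N$ denotes their number. They cut $M$ into *pieces*. There is a pair of pants $P$ of sign $\varepsilon_P$ for each vertex. There is also an annulus for each edge with $h_e=2$, and we give it the sign opposite to that of its neighbours. Thus each neck $\nu$ has a positive and a negative side, which we indicate by subscripts $\pm$.

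The critical graph in a pair of pants is a theta graph. Indeed, its vertices are trivalent, and the other possibility, a dumbbell, violates the triangle inequalities implied by Lemma 2.2(2).

The bands of height one centred on the necks tile $M$. Let $h$ be holomorphic off the zeros of $\varphi$ and integrable. In a cylinder, the circular means of $h$ are constant and those of $|h|$ are convex in the height. Hence
$$\sum_\nu\int_\nu h\,ds=\int_Mh\,|\varphi|,\qquad \sum_\nu\int_\nu|h|\,ds\le\int_M|h||\varphi|. \tag{2.2}$$

For a neck $\nu$ of $P$, choose a flat coordinate $\zeta$ with $d\zeta^2=\varphi$, such that $\nu=\{\operatorname{Im}\zeta=0\}$ and $P$ lies in $\operatorname{Im}\zeta\le0$. We take $\zeta_-=-\zeta_+$ and put $z=e^{2\pi i\zeta/l_\nu}$. The *middle circle* is $\operatorname{Im}\zeta=-\frac14$, and the *collar* lies between it and $\nu$. Let $P'\subset P$ be the part bounded by the middle circles.

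Attaching the discs $|z|\le1$ turns $P$ into a sphere $\bar P$. We call the points $z=0$ its *centres* and the discs $\operatorname{Im}\zeta>-\frac12$ its *faces*. Fix an affine coordinate $x$ on $\bar P$ with its pole at a centre.

Extend the vectors of Lemma 2.2 to vectors $\mathbf v_{P,\nu}$ for all pieces by requiring $\mathbf v_+=-\mathbf v_-$ at each neck. Choose a rotated stereographic coordinate $w=w_{P,\nu}$ vanishing at the direction $\mathbf c^\infty_{P,\nu}$ of $\mathbf v_{P,\nu}(l^\infty)$. We arrange that
$$w_-(-\mathbf c)=\overline{w_+(\mathbf c)} .$$
A family $c=(c_{P,\nu})$ of small complex numbers then describes points $\mathbf c_{P,\nu}\in S^2$. Choose Möbius maps $S_{P,c}$, holomorphic in $c$, with $S_{P,0}=\mathrm{id}$ and
$$w\circ S_{P,c}=c_{P,\nu}+\mu_{P,\nu}(c)\,w+O(w^2).$$

Let $\mathcal N$ be a real subspace of the $c$-space complementary to the infinitesimal rotations at $0$. It has dimension $4N-3$. After a rotation, the directions of the $\mathbf v_{P,\nu}(l)$ are described by some $c^*\in\mathcal N$, and $c^*\to0$ as $m\to\infty$.

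For a holomorphic quadratic differential $q$ on $P$, write $Q=q/\varphi$. Define $W_{P,\nu}(c,q)\in\mathfrak{sl}_2(\mathbb C)$ by
$$\sum_{\nu\subset\partial P}W_{P,\nu}=0,\qquad W_{P,\nu}\text{ acts on the line }\mathbf c_{P,\nu}\text{ by the scalar }\int_\nu Q\,ds. \tag{2.3}$$
The homogeneous system has only the zero solution, because up to three nonzero nilpotent matrices with distinct kernels are independent. For a pair of pants, existence follows by counting dimensions. For an annulus, it follows because the two integrals agree.

## 3. Loop group theory for the pieces

### 3.1. Nilpotent potentials

Fix $0<\alpha<1$. Let $\mathcal W$ be the Wiener algebra of the circle $|\lambda|=1$, and let $\mathcal W^+$ be its subalgebra without negative powers. We use two standard results [PS, DPW].

- *Iwasawa decomposition.* Every $\Phi\in SL_2(\mathcal W)$ factors uniquely and real analytically as $FF_+$. Here $F$ is unitary, $F_+\in SL_2(\mathcal W^+)$, and $F_+(0)$ is positive Hermitian.
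- *Zero curvature criterion.* A map into a symmetric space is harmonic if and only if its Maurer–Cartan form remains flat when $\alpha'_{\mathfrak p},\alpha''_{\mathfrak p}$ are replaced by $\mu^{-1}\alpha'_{\mathfrak p},\mu\alpha''_{\mathfrak p}$, for all $\mu\in S^1$.

**Theorem 3.1.** *For holomorphic $\mathfrak{sl}_2(\mathbb C)$-valued one-forms $\Xi$ that are small in $C^\alpha(P)$, there is $R\in C^{1,\alpha}(P,SL_2(\mathbb C))$, real analytic in $\Xi$ and equal to $I$ for $\Xi=0$, with the following properties.*

1. *$dR+\Xi^*$ is the sum of a real-linear function of the periods of $\Xi$ and a term vanishing to second order at $\Xi=0$.*
2. *If $\Xi$ annihilates a holomorphic line field $G:P\to\mathbb CP^1$, and hence is nilpotent, then $f=R\cdot G$ is harmonic.*
3. *In that case $\operatorname{Fl}(f,\gamma)=V+V^*+O(\|\Xi\|^2_{C^\alpha(P')})$, where $V=\oint_\gamma\Xi$. The remainder is real analytic in $\Xi|_{P'}$.*

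*Proof.* Choose free generators $\gamma_j$ of $\pi_1(P')$, and forms $\varpi_j$, holomorphic near $P$, with periods dual to them. Let $V_j=\oint_{\gamma_j}\Xi$. For $Y_j\in\mathfrak{sl}_2(\mathcal W^+)$ consider the potential
$$\eta=(\lambda^{-1}-1)\,\Xi+(\lambda-1)\sum_jY_j(\lambda)\varpi_j .$$
Solve $d\Phi=\Phi\eta$ with $\Phi=I$ at the base point. By the Picard series, the monodromy along $\gamma_j$ is $\exp((\lambda-1)Z_j)$. Here $Z_j\in\mathfrak{sl}_2(\mathcal W)$ is analytic in $(\Xi|_{P'},Y)$, with linear part $-\lambda^{-1}V_j+Y_j$.

The monodromy is unitary if the Fourier coefficients satisfy $(Z_j)_k=(Z_j)^*_{-1-k}$ for $k\ge0$. At the origin, the $Y$-derivative of these equations is the identity. So they have an analytic solution $Y_j=-V_j^*+O(\|\Xi\|^2_{C^\alpha(P')})$.

Write $\Phi=FF_+$. The monodromy is unitary and is trivial at $\lambda=1$. Hence $F_+$ and $F(1)$ are single valued. Put $R=F(1)F_+(0)$.

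Let $X=\int\Xi$ and $X_1=\sum V_j^*\int\varpi_j$. To first order,
$$F=I+\lambda^{-1}X-\lambda X^*+K_1,\qquad F_+(0)=I+K_2,$$
where $K_1$ and $K_2$ are the skew-Hermitian and Hermitian parts of $X_1-X$. Thus $R=I-X^*+X_1$ to first order, which proves (1).

For (2), choose locally a holomorphic $SL_2$-valued function $H$ whose first column spans $G$. Choose an $SU(2)$-valued $k$ such that $k^{-1}F_+(0)H$ is upper triangular. The potential of $\Phi H$ has strictly upper triangular $\lambda^{-1}$-term, and $\Phi H=(Fk)(k^{-1}F_+H)$. Comparing coefficients and using unitarity gives
$$(Fk)^{-1}d(Fk)=\begin{pmatrix}*&\lambda^{-1}\beta_1-\bar\beta_2\\ \beta_2-\lambda\bar\beta_1&*\end{pmatrix},$$
with $\beta_1,\beta_2$ of type $(1,0)$ and diagonal independent of $\lambda$. Put $\lambda=\mu^2$ and conjugate by $\operatorname{diag}(\mu^{1/2},\mu^{-1/2})$. The zero curvature criterion shows that the line of the first column of $F(1)k$ is harmonic. This line is $R\cdot G$.

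Finally, at $\lambda=1$,
$$d(\partial_\lambda F\,F^{-1})=-\operatorname{Ad}(Fk)\begin{pmatrix}0&\beta_1\\\bar\beta_1&0\end{pmatrix}=\tfrac12\bar\partial f .$$
So $\operatorname{Fl}(f,\gamma_j)=-Z_j(1)$, which gives (3). ∎

### 3.2. The model maps

Let $\mathcal H$ be the space of odd real harmonic one-forms on $\hat M$, and let $\mathcal H_{\mathbb Z}$ be the lattice of those with integer periods. Lift and orient each core curve so that $\omega$ has positive period on it. These periods are independent functionals on $\mathcal H$: arcs crossing the cylinders from a zero to a zero lift to dual odd cycles. So we can fix $\theta^0\in\mathcal H$ with period $2\pi$ on every core curve.

Call $(T,\vartheta)\in\mathbb R_+\times\mathcal H$ *admissible* if
$$\theta:=T\operatorname{Re}\omega+\vartheta\in\theta^0+4\pi\mathcal H_{\mathbb Z}.$$
Then $n_\nu=\frac1{2\pi}\oint_\nu\theta$ is an odd integer. Moreover, $\exp(i\int\theta)$ along an arc joining two zeros does not depend on the admissible pair, because twice that integral is a period.

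An *admissible sequence* is a sequence of such pairs with $T\to\infty$ and $\vartheta\to\vartheta_\infty$. Along it $2\pi n_\nu/(Tl_\nu)\to1$. We put $t=e^{-T}$. In the rest of this section $m$ is fixed, and all limits refer to an admissible sequence.

On the double cover of a piece, let $\psi$ be the following odd holomorphic form with the same boundary periods as $\vartheta$. For an annulus it is a constant multiple of $\omega$. For a pair of pants it is $p/\omega$, where $p$ is a quadratic differential on $\bar P$ with at most double poles at the centres. The components of the double cover are planar, so
$$\psi-\vartheta=d\chi$$
for an odd function $\chi$, which we choose linear in $\vartheta$.

**Lemma 3.2.** *For large $T$ there are rational maps $G_T:\bar P\to S^2$, unbranched off the centres, of degree $\frac12(n_1+n_2+n_3-1)$ for a pair of pants and of degree $n$ for an annulus. They map each attached disc into an $o(1)$-neighbourhood of $\mathbf c^\infty_{P,\nu}$. Locally uniformly in $-\frac12<\operatorname{Im}\zeta\le0$, on the sheet $\omega=d\zeta$,*
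$$w\circ G_T=\kappa\exp\Big(i\chi+i\int_s\theta-T\big(\operatorname{Im}\zeta+\tfrac12\big)\Big)(1+o(1)). \tag{3.1}$$
*Here $s$ is a fixed zero of $\varphi$ on the boundary of the cylinder containing $\nu$, and the path lies in that cylinder. The constant $\kappa=\kappa_{P,\nu}\neq0$ does not depend on the sequence.*

The proof is in Section 5.2.

After passing to a subsequence, (3.1) shows that $t^{-1/2}z^{-n}\,w\circ G_T$ converges to a nowhere vanishing holomorphic function $E=E_{P,\nu}$ with single-valued logarithm. On a neck, using the sheet $\omega=d\zeta_+$, we obtain
$$E_+E_-=\kappa_\nu\,e^{i(\chi_+-\chi_-)} . \tag{3.2}$$
Here $\chi$ belongs to $\vartheta_\infty$, and $\kappa_\nu$ does not depend on the sequence.

### 3.3. Harmonic maps on the pieces

For a map $f:P\to S^2$, write $w$ for $w\circ f$ near $\nu$. Define functions $a,b$ on $\nu$ by
$$\partial w=iTt^{1/2}z^n\,a\,d\zeta,\qquad \partial\bar w=-iTt^{1/2}z^{-n}\,b\,d\zeta .$$
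Our parameters are $c$, a holomorphic vector field $\xi$ on $P$, and a holomorphic quadratic differential $q$ on $P$. The last two carry the $C^\alpha(P)$-norm.

**Theorem 3.3.** *Fix $(c^0,\xi^0,q^0)$ with $c^0$ small. For parameters in a fixed ball about this point and large $T$, there are harmonic maps $f_P\in C^{1,\alpha}(P,S^2)$ and numbers $\delta=\delta_{P,\nu}$ such that on each neck*
$$a+\delta z^{-n}\to A:=\mu(c)Ee^{i\,d\zeta(\xi)},\qquad b\to(1+|c|^2)^2\frac QA,\qquad w\to c \tag{3.3}$$
*in $C^\alpha(\nu)$. With $\nu$ oriented as part of $\partial P$,*
$$(tT)^{-1}\operatorname{Fl}(f_P,\nu)\to i(W-W^*). \tag{3.4}$$
*The convergence is $C^1$ in the parameters. Moreover, $f_P$ is homotopic to $S_{P,c}\circ G_T$ through maps sending each neck into an $o(1)$-neighbourhood of $\mathbf c_{P,\nu}$.*

The term $\delta z^{-n}$ compensates for the fact that an exact form has no residue.

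*Proof.* **Step 1: the holomorphic map.** On each collar expand $U_\xi=Ee^{i\,d\zeta(\xi)}=\sum u_kz^k$. For a holomorphic vector field $\xi'\in C^{1,\alpha}(P')$, written in the coordinate $x$, put
$$U^T_{\xi'}=t^{-1/2}z^{-n}\,w\circ G_T(x+\xi'/T)$$
on the middle circles. Then $U^T_{\xi'}\to U_{\xi'}$ in $C^{1,\alpha}$, uniformly for bounded $\xi'$.

Let $\Pi_-$ be the projection onto negative powers of $z$. We solve
$$\Pi_-U^T_{\xi'}=\sum_{k<0,\ k\ne-n}\frac n{n+k}\,u_kz^k \tag{3.5}$$
on all middle circles of $P$. There $|z|>1$, and $|n/(n+k)-1|\le2k^2/n$. So the right side tends to $\Pi_-U_\xi$, and the limit equation is solved by $\xi'=\xi$.

Consider the linearization of the limit equation in $\xi'$. Its kernel and cokernel are $H^0$ and $H^1$ of the line bundle obtained from $T\bar P(-\text{centres})$ by regluing along the middle circles with $U_\xi$. Since $U_\xi$ has winding number zero, this bundle has degree $0$ or $-1$. So the linearization is onto, with finite-dimensional kernel. Restrict $\xi'-\xi$ to a complement of the kernel at $\xi^0$. For $\xi$ near $\xi^0$, the contraction principle gives a solution $\xi'=\xi+o(1)$ of (3.5), holomorphic in $\xi$.

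Write $U^T_{\xi'}=\sum u'_kz^k$. By (3.5), the map $\tilde G=G_T(x+\xi'/T)$ extends holomorphically from $P'$ over the collars. There
$$d(w\circ\tilde G)=\frac{2\pi in}{l_\nu}\,t^{1/2}z^n\tilde U\,d\zeta,\qquad \tilde U=\sum_{k<0,\,k\neq-n}u_kz^k+\sum_{k\ge0}\Big(1+\frac kn\Big)u'_kz^k .$$
Hence $\tilde U=U_\xi-u_{-n}z^{-n}+o(1)$ in $C^\alpha$. Since $u_{-n}=O(n^{-\alpha})$, the term $u_{-n}z^{-n}$ is bounded in $C^\alpha$ and tends uniformly to zero. Therefore $1/\tilde U$ is bounded in $C^\alpha$, and $\tilde G$ is unbranched on all of $P$.

Put $G=S_{P,c}\circ\tilde G$. The function $w\circ\tilde G$ has mean zero on $\nu$, so $w\circ G=c+O(T^2t^{1/2})$ in $C^{1,\alpha}(\nu)$.

**Step 2: the quadratic differential.** The differential $u_{-n}z^{-n}q/U_\xi$ tends uniformly to zero on the collar. By Cauchy's formula in the coordinate $x$, it is the sum of an integral $q_\nu$ over $\nu$ and an integral over the middle circle. Each tends smoothly to zero away from its contour, and $q_\nu$ is holomorphic on $P$. Put $\tilde q=q-\sum_\nu q_\nu$. Then $\tilde q\to q$ on $P'$, and
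$$\tilde q/\tilde U\to q/U_\xi\quad\text{in }C^\alpha(\nu).$$

**Step 3: the potential.** Put
$$\Xi=\frac{tT^2\,\tilde q}{dG}\begin{pmatrix}-G&G^2\\-1&G\end{pmatrix}.$$
This expression is equivariant under Möbius transformations. It annihilates $G$, and it is holomorphic because $G$ is unbranched. Its boundary values give
$$\|\Xi\|_{C^\alpha(P)}=O(T^2t^{1/2}),\qquad \|\Xi\|_{C^\alpha(P')}=O(T^2t^{3/4}).$$
Let $f_P=R\cdot G$ as in Theorem 3.1. Then $R=I+O(T^2t^{1/2})$ and $dR=-\Xi^*+O(T^2t^{3/4})$.

Work in the coordinate $w$ at a neck. The matrix $\left(\begin{smallmatrix}\bar c&1\\-\bar c^2&-\bar c\end{smallmatrix}\right)$ generates a vector field with value $(1+|c|^2)^2$ at $c$. Hence, in $C^\alpha(\nu)$,
$$\partial w=dG+O(t^{2/3}),\qquad \partial\bar w=(1+|c|^2)^2\,\frac{tT^2\tilde q}{dG}+O(t^{2/3}).$$
This proves (3.3) with $\delta=\mu(c)u_{-n}$.

On the middle circle, $G\to c$ and $dG/(G-c)=iT(1+o(1))\,d\zeta$. The boundary orientation is that of decreasing $\operatorname{Re}\zeta$. So $V_\nu=\oint_\nu\Xi$ satisfies
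$$V_\nu\binom c1=tT^2\oint\frac{(G-c)\,\tilde q}{dG}\binom G1=itT\Big(\int_\nu Q\,ds\Big)\binom c1+o(tT).$$
Since $\sum_\nu V_\nu=0$, uniqueness in (2.3) gives $V_\nu/(tT)\to iW_{P,\nu}$. The remainder in Theorem 3.1(3) is $O(T^4t^{3/2})$, and (3.4) follows.

The objects $G,\tilde q,\Xi,\delta$ are holomorphic in the parameters. By Cauchy's inequalities, the estimates for them also hold for their derivatives on a smaller ball. The remainders in Theorem 3.1 are analytic maps independent of $T$. This gives the $C^1$ convergence. For the homotopy, contract $R$ to $I$ and $\xi'$ to $0$, and note that the collars are mapped into small discs. ∎

## 4. Application to the existence problem

### 4.1. The limit equations

Let $\mathcal T=\bigoplus_\nu(\mathbf c^\infty_{+,\nu})^\perp\subset(\mathbb R^3)^N$. Let $\mathcal T_0\subset\mathcal T$ consist of the families with sum zero. It has dimension $2N-3$. Denote by $\operatorname{pr}$ the orthogonal projection of $(\mathbb R^3)^N$ onto $\mathcal T_0$.

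For $c\in\mathcal N$ and parameters $(\xi_P,q_P)$ on all pieces, consider the following system on the necks:
$$\begin{gathered}A_+=(1+|c_-|^2)^2\frac{Q_-}{A_-},\qquad A_-=(1+|c_+|^2)^2\frac{Q_+}{A_+},\\ c_+=\bar c_-,\qquad \operatorname{pr}\big(i(W_+-W_+^*)+i(W_--W_-^*)\big)_\nu=0 .\end{gathered} \tag{4.1}$$

**Theorem 4.1.** *For large $m$ there is an admissible sequence for which (4.1) has a solution with invertible linearization. Its component $c$ tends to $0$ as $m\to\infty$.*

*Proof.* **Step 1: reduction to finite dimensions.** Put $k_\nu(c)=\log\big(\mu_+\mu_-(1+|c_+|^2)^{-2}\big)$. We look for solutions with $Q$ close to $1$ on the necks. Given $c_+=\bar c_-$, formula (3.2) turns the first line of (4.1) into
$$q_+=q_-,\qquad i\,d\zeta_+(\xi_+-\xi_-)=\log Q-k_\nu(c)-\log\kappa_\nu-i(\chi_+-\chi_-).$$
This rewriting does not affect invertibility of the linearization.

For a line bundle on $M$, consider the map taking piecewise holomorphic $C^\alpha$ sections to their jumps. Its kernel is $H^0$ and its cokernel is $H^1$. We have $H^1(K^2)=0$, $H^0(K^{-1})=0$ and $H^1(K^{-1})=\mathcal Q^*$. So $q$ must lie in $\mathcal Q$. The fields $\xi_P$ then exist, uniquely, exactly when
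$$\sum_\nu\int_\nu\big(\log Q-k_\nu(c)+k_\nu(c^*)\big)\frac p\varphi\,ds=\mathcal E(p)\qquad\text{for all }p\in\mathcal Q, \tag{4.2}$$
where
$$\mathcal E(p)=\sum_\nu\int_\nu\big(k_\nu(c^*)+\log\kappa_\nu+i(\chi_+-\chi_-)\big)\frac p\varphi\,ds .$$
The same elimination applies to the linearized system. It therefore suffices to find a nondegenerate solution $(q,c)\in\mathcal Q\times\mathcal N$ of (4.2) and the second line of (4.1).

**Step 2: choice of the sequence.** On each piece $d(\chi\,p/\omega)=-\vartheta_\infty\wedge p/\omega$. By Stokes' theorem,
$$\mathcal E(p)=\mathcal E_0(p)+i\int_M\vartheta_\infty\wedge\frac p\omega ,$$
where $\mathcal E_0$ does not depend on the sequence. By Hodge theory, the last term defines a real isomorphism $\mathcal H\to\mathcal Q^*$. Let $\vartheta^*$ be the preimage of $-\mathcal E_0$.

The curves $\hat M$ converge to a smooth curve as $m\to\infty$. So the $L^2$ covering radius of $4\pi\mathcal H_{\mathbb Z}$ is bounded by a constant $C_0$ independent of $m$. For each $T$ choose an admissible $(T,\vartheta)$ with $\|\vartheta-\vartheta^*\|\le C_0$, and pass to a subsequence. Then
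$$|\mathcal E(p)|\le C\|p\|_{\varphi_m}=CL^{-1/2}\|p\|_{\hat\varphi_m}, \tag{4.3}$$
with $C$ independent of $m$.

**Step 3: the linearization for large $m$.** Write $q=L\hat q$, and divide the last equation of (4.1) by $L$. At $(\hat q,c)=(\hat\varphi_m,c^*)$ we have $Q=1$, and the matrices $W_{P,\nu}=\mathbf v_{P,\nu}(l)$ are Hermitian. So the second line of (4.1) holds there, and (4.2) holds up to $O(L^{-1/2})$.

Consider the ball of radius $L^{-2/5}$ about this point. The necks have $\hat\varphi_m$-distance at least $\frac12L^{-1/2}$ from the zeros, which are uniformly simple. In a fixed smooth metric this gives $|\hat\varphi_m|\ge C^{-1}L^{-1/3}$ on the necks. Hence $Q\to1$ uniformly on the necks, throughout the ball. By (2.2), the $\hat q$-derivative of (4.2) tends uniformly to $B_{\varphi_\infty}$.

By Proposition 2.3(3),
$$\int_\nu\frac p{\varphi_m}\,ds\to l^\infty_\nu\int_M\frac p{\varphi_\infty}|\varphi_\infty| .$$
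So the $c$-derivative of (4.2) converges. It also follows that the $\hat q$-derivative of $W_{P,\nu}/L$ tends to a complex multiple of $\mathbf v_{P,\nu}(l^\infty)$, with a factor independent of $P$ and $\nu$. Since $\mathbf v_++\mathbf v_-=0$, the $\hat q$-derivative of the last equation tends to zero.

The linearization thus converges, uniformly on the ball, to a block triangular map. One diagonal block is the nondegenerate form $B_{\varphi_\infty}$. The other is the $c$-derivative of the second line of (4.1) at $c=0$, with eigenvalues $l_\nu^\infty$ in (2.3).

**Step 4: the second block.** Its domain and target have dimension $4N-3$, so it suffices to prove injectivity. We write $\mathbf c,\mathbf v$ for the limit configuration.

A variation of the points of $P$ is induced by an infinitesimal Möbius transformation:
$$\dot{\mathbf c}=\rho_P\times\mathbf c+\beta_P^\perp,\qquad \rho_P,\beta_P\in\mathbb R^3,$$
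where $\perp$ denotes the component orthogonal to $\mathbf c$. The matrices $W$ change by conjugation. So $i(W-W^*)$ changes by a fixed nonzero multiple of $\beta_P\times\mathbf v_{P,\nu}$.

Suppose that the variation lies in the kernel. The family $\big((\beta_+-\beta_-)\times\mathbf v_+\big)_\nu$ belongs to $\mathcal T_0$, because $\sum_\nu\mathbf v_{P,\nu}=0$ for each piece. Hence it vanishes. By Lemma 2.2(3), all pairs of pants have the same vector $\beta$. For an annulus, the components of $\rho_P,\beta_P$ along its axis do not move its two points. So we may take $\beta_P=\beta$ for every piece.

The equation $c_+=\bar c_-$ says that the two points are antipodal. Its linearization is
$$(\rho_+-\rho_-)\times\mathbf c_++2\beta^\perp=0 .$$
Take the scalar product with $l^\infty_\nu\beta$ and sum over $\nu$. The terms containing $\rho$ cancel, leaving $\sum l^\infty_\nu|\beta^\perp|^2=0$. Hence $\beta=0$. Lemma 2.2(3) now shows in the same way that the $\rho_P$ may be taken equal. The variation is therefore a rotation, and it vanishes because it lies in $\mathcal N$.

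The limit linearization is thus invertible. The error $O(L^{-1/2})$ is small compared with the radius $L^{-2/5}$. The contraction principle gives a nondegenerate solution in the ball. ∎

### 4.2. Gluing the pieces

*Proof of Theorem 1.1.* Fix $m$ large, and apply Theorem 3.3 about the solution of Theorem 4.1. For $c\in\mathcal N$ consider the equations
$$\begin{gathered}a_++\delta_+z_+^{-n}=b_-,\qquad a_-+\delta_-z_-^{-n}=b_+,\\ w_+=\bar w_-\ \text{ at }\zeta=0,\qquad (tT)^{-1}\operatorname{pr}(\Delta_\nu)_\nu=0,\end{gathered} \tag{4.4}$$
where $\Delta_\nu=\operatorname{Fl}(f_+,\nu)+\operatorname{Fl}(f_-,\nu)$. This system converges to (4.1) in $C^1$ on a fixed ball. Hence it has a solution for all large $T$ in the sequence, and these solutions converge to that of Theorem 4.1.

Define $f=\varepsilon_Pf_P$ on each piece. We claim that $f$ is $C^1$.

In the coordinate $w_+$, the jump of $f$ across $\nu$ is $D=w_+-\bar w_-$. We have $z_-=z_+^{-1}$ and $d\zeta_-=-d\zeta_+$. So the first line of (4.4) says that the jumps of the $\zeta$- and $\bar\zeta$-derivatives are constant along $\nu$. The tangential derivative of $D$ has mean zero, so it vanishes. The third equation then gives $D=0$. Thus $f$ is continuous, and its normal derivative jumps by a constant $j_\nu\in\mathbb C$.

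By the definition of the flux, up to a fixed nonzero factor,
$$\Delta_\nu=\int_\nu f\times(dw_+)^{-1}(j_\nu)\,ds .$$
For $m$ and then $T$ large, $f|_\nu$ is arbitrarily close to $\mathbf c^\infty_{+,\nu}$. Hence the linear map $(l_\nu j_\nu)\mapsto(\Delta_\nu)$ given by this formula is arbitrarily close to a fixed isomorphism $\mathbb C^N\to\mathcal T$. The pair of maps $(\sum_\nu,\operatorname{pr})$ is injective on $\mathcal T$.

Now $\sum_\nu\Delta_\nu=0$, because the total flux out of each piece vanishes. Also $\operatorname{pr}(\Delta_\nu)_\nu=0$ by (4.4). Therefore all $j_\nu$ vanish, which proves the claim.

So $f$ is $C^1$ and harmonic off finitely many circles. It is then weakly harmonic, and hence smooth by elliptic regularity.

To compute the degree, count preimages of a point away from all $\pm\mathbf c_{P,\nu}$. The antipodal map reverses orientation. So Lemma 3.2 and the last assertion of Theorem 3.3 give
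$$\deg f=\sum_P\varepsilon_P\deg G_T=\frac12\sum_P\varepsilon_P\sum_{\nu\subset\partial P}n_\nu-\frac12\sum_{\text{pants }P}\varepsilon_P .$$
Each neck occurs in the double sum once with each sign. Thus $\deg f=d$ by (2.1).

Each piece covers a fixed open subset of $S^2$ at least $\deg G_T$ times. So the energy tends to infinity with $T$. A $\pm$holomorphic map of degree $d$ has energy $4\pi|d|$, and the last assertion follows. ∎

*Proof of Corollary 1.2.* For $|d|<g$ use Theorem 1.1, or constant maps if $g=1$. For $|d|\ge g$, harmonic maps are $\pm$holomorphic [EW], and the rest is classical [ACGH].

Meromorphic functions exist in every degree at least $g+1$. Constants cover the case $g=d=0$. On a non-hyperelliptic curve of genus $g\geq 3$, projecting the canonical curve from $g-2$ general points gives a function of degree $g$. On a hyperelliptic curve, every function of degree at most $g$ is a rational function of the one of degree two. So degree $g$ occurs exactly when $g$ is even. A torus has no function of degree one. ∎

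**Remark 4.2.**

1. The bound $|d|\le g-1$ of Eells and Wood appears here as half the number of pairs of pants in $M$.
2. The proof uses the round metric of $S^2$. It gives no effective bound for the least energy of a harmonic map of degree $d$.

## 5. Appendix: two auxiliary results

### 5.1. Nondegeneracy of Forni's form

*Proof of Theorem 2.1.* Nondegeneracy is an open condition and is invariant under scaling. Suppose that $\det B_\varphi=0$ on all of $\mathcal Q^\circ$.

The odd cohomology spaces $H_\varphi\subset H^1(\hat M,\mathbb C)$ form a symplectic local system of rank $6g-6$ over the connected manifold $\mathcal Q^\circ$. The form $pq/\omega^3$ has at most double poles without residues, at points where $\omega$ has double zeros. So it defines a class in $H_\varphi$. By Stokes' theorem, $B_\varphi(p,q)$ is a nonzero constant times the cup product $\langle[pq/\omega^3],[\bar\omega]\rangle$. For $h\in H_\varphi$, let $\mathcal D(\varphi,h)$ be the determinant of the bilinear form $\langle[pq/\omega^3],h\rangle$ on $\mathcal Q$.

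**Step 1: $\mathcal D$ vanishes identically.** In a flat local trivialization, $\mathcal D(\varphi,\overline{[\omega_{\varphi'}]})$ is holomorphic in $\varphi$ and antiholomorphic in $\varphi'$. It vanishes on the diagonal, and hence everywhere.

Fix $\varphi$. Let $Z\subset H_\varphi$ be the Zariski closure of the values of $[\omega_{\varphi'}]$ on the universal cover of $\mathcal Q^\circ$. Then $Z$ is irreducible and monodromy invariant, and $\mathcal D(\varphi,\cdot)$ vanishes on its complex conjugate. We show that $Z=H_\varphi$.

The group $\pi_1(\mathcal Q^\circ)$ is generated by meridians of the discriminant. Each acts by a transvection $h\mapsto h+k\langle h,\delta\rangle\delta$ with $\delta$ real, by the Picard–Lefschetz formula [La]. Indeed:

- For $g\ge3$ the bundle $K^2$ is very ample. A general point of the discriminant has exactly one double zero, so $\hat M$ acquires one node.
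- For $g=2$, write $M$ as $y^2=P_6(x)$ and $\varphi=P_2(x)dx^2/P_6(x)$. Then $H_\varphi$ is the first cohomology of the genus three curve $v^2=P_2P_6$. At a general point of each component of the discriminant, exactly two of its branch points collide.

Suppose that such a transvection is nontrivial. Then $\langle\cdot,\delta\rangle$ does not vanish identically on $Z$. Otherwise, differentiating in $\varphi'$ would make the real class $\delta$ orthogonal to all $p/\omega$, and hence zero. Iterating the transvection now gives $Z+\mathbb C\delta=Z$.

These classes $\delta$ span $H_\varphi$. For a class orthogonal to all of them is monodromy invariant, whereas the loop $e^{is}\varphi$, $0\le s\le2\pi$, acts by $-1$. Thus $Z=H_\varphi$, and $\mathcal D\equiv0$.

**Step 2: a class with $\mathcal D\ne0$.** Let $r\in\mathcal Q$. At each zero $s$ of $\varphi$, evaluate differentials in a coordinate with $\varphi=x\,dx^2$. The residue formula for the cup product gives
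$$\langle[pq/\omega^3],[r/\omega]\rangle=\text{const}\cdot\sum_sp(s)q(s)r(s), \tag{5.1}$$
with a nonzero constant. This is the Donagi–Markman cubic of the Hitchin system; compare [Ba].

Take $\varphi$ general and $g\ge3$. The general position theorem [ACGH, Ch. III] says that any $k$ points of a general hyperplane section of an irreducible nondegenerate curve in $\mathbb P^k$ are linearly independent. For the bicanonical curve, it shows that any $3g-4$ of the $4g-4$ evaluations form a basis of $(\mathcal Q/\mathbb C\varphi)^*$. Since $g+1\le3g-4$, we can choose $r$ vanishing at exactly $g$ of the zeros. Then (5.1) has kernel exactly $\mathbb C\varphi$.

For $g=2$, the zeros form two pairs under the hyperelliptic involution, which acts trivially on $\mathcal Q$. The members of a pair contribute equally to (5.1), and the two pairs give independent evaluations. So the same conclusion holds for general $r$.

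Finally, $B_\varphi(\varphi,\varphi)\ne0$. Hence $\mathcal D(\varphi,[r/\omega]+\epsilon[\bar\omega])$ has a nonzero linear term in $\epsilon$. This contradicts Step 1. ∎

### 5.2. Asymptotics of the model maps

*Proof of Lemma 3.2.* Put $\Theta=T\omega+\psi$. The exponent in (3.1) has differential $i\Theta$, whose period is $2\pi in$. For an annulus, the two coordinates $w$ are reciprocal up to a constant. So (3.1), without the error term, defines $G_T$.

Let $P$ be a pair of pants. For large $T$, the odd integers $n_1,n_2,n_3$ satisfy the strict triangle inequalities. Take cycles of lengths $n_1$ and $n_2$ that share $\frac12(n_1+n_2-n_3+1)$ consecutive symbols in opposite order. Their product is an $n_3$-cycle. Riemann's existence theorem gives a rational map $G_T$ of the stated degree, branched only at the centres, with multiplicities $n_1,n_2,n_3$. We normalize its critical values to be the $\mathbf c^\infty_{P,\nu}$.

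In a flat coordinate, $G_T$ is a ratio of solutions of $y''+\frac12\mathcal Sy=0$, where $\mathcal S$ is its Schwarzian. With three singular points, the Schwarzian is determined by the exponents. Thus $2\mathcal S\,d\zeta^2$ is a fixed differential plus the differential with at most double poles at the centres and leading terms $(2\pi n_\nu/l_\nu)^2d\zeta^2$. It follows that $2\mathcal S-(\Theta/d\zeta)^2$ is bounded uniformly in $T$ away from the zeros of $\varphi$. It vanishes at the centres, because the exponents agree there.

We apply the Liouville–Green approximation [Ol, Ch. 6]. With $X=\frac12\int\Theta$, the function $Y=(\Theta/d\zeta)^{1/2}y$ satisfies $Y_{XX}+(1+\epsilon)Y=0$. Consider a vertical ray from a centre that keeps a fixed distance from the zeros. Along it, $\operatorname{Im}X$ is monotone and $\int|\epsilon\,dX|=O(1/T)$. The Volterra equation for the solution recessive at the centre $\nu$ therefore gives, after normalization,
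$$y_\nu=\exp\Big(\frac i2\int_s\Theta\Big)\big(1+O(T^{-1})\big),\qquad y_\nu'=\frac{iT}2\,y_\nu\big(1+O(T^{-1})\big). \tag{5.2}$$
Here $s$ is a fixed vertex of the theta graph, and we use the sheet belonging to the face $\nu$. The rays cover that face, and all but two of them continue across the graph into the other faces.

Regard the $y_\nu$ as forms of weight $-\frac12$ near $s$. On the edge between two faces, the two branches of $\Theta$ are opposite. By (5.2), the Wronskian of the corresponding solutions is $T(1+o(1))$ times a fixed fourth root of unity. These Wronskians are the coefficients of the linear relation among $y_1,y_2,y_3$. So the Möbius transform of $G_T$ with values $0,\infty,1$ at the centres is $(\kappa'+o(1))\,y_1/y_2$, where $\kappa'\neq0$ is fixed. Since $\chi(s)=0$, this proves (3.1) in face 1, on the rays that cross into face 2.

On the whole of face 1, the derivative of $y_2/y_1$ is the Wronskian divided by $y_1^2$, and so it is given by (5.2). To reach an arbitrary point, start on one of the rays just treated, closer to the graph than that point. Integrate first horizontally and then vertically towards the centre. The initial value and the horizontal part are exponentially smaller than the result. Laplace's method on the vertical part gives (3.1).

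Finally, $y_1$ has no zeros in the attached disc apart from the centre. So $w\circ G_T$ vanishes there only at the centre, to order $n_1$. By (3.1), $n_1$ is also its winding number on the neck, so it has no poles in the disc. By the maximum principle it is small there. The other faces are treated in the same way. ∎

## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

[AJ] R. Assimos, J. Jost, *Harmonic maps from surfaces of arbitrary genus into spheres*, arXiv:1910.13966.

[Ba] D. Balduzzi, *Donagi–Markman cubic for Hitchin systems*, Math. Res. Lett. 13 (2006).

[DPW] J. Dorfmeister, F. Pedit, H. Wu, *Weierstrass type representation of harmonic maps into symmetric spaces*, Comm. Anal. Geom. 6 (1998).

[DW] J. Dorfmeister, P. Wang, *Willmore surfaces in spheres: the DPW approach via the conformal Gauss map*, arXiv:1903.00883.

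[EL] J. Eells, L. Lemaire, *A report on harmonic maps*, Bull. London Math. Soc. 10 (1978).

[EW] J. Eells, J. C. Wood, *Restrictions on harmonic maps of surfaces*, Topology 15 (1976), 263–266.

[FLP] A. Fathi, F. Laudenbach, V. Poénaru, *Travaux de Thurston sur les surfaces*, Astérisque 66–67 (1979).

[Fo] G. Forni, *Deviation of ergodic averages for area-preserving flows on surfaces of higher genus*, Ann. of Math. 155 (2002).

[HM] J. Hubbard, H. Masur, *Quadratic differentials and foliations*, Acta Math. 142 (1979).

[Ka] N. Kapouleas, *Complete constant mean curvature surfaces in Euclidean three-space*, Ann. of Math. 131 (1990).

[La] K. Lamotke, *The topology of complex projective varieties after S. Lefschetz*, Topology 20 (1981).

[Le1] L. Lemaire, *Applications harmoniques de surfaces riemanniennes*, J. Differential Geom. 13 (1978), 51–78.

[Le2] L. Lemaire, *Harmonic nonholomorphic maps from a surface to a sphere*, Proc. Amer. Math. Soc. 71 (1978), 299–304.

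[MP] R. Mazzeo, F. Pacard, *Constant mean curvature surfaces with Delaunay ends*, Comm. Anal. Geom. 9 (2001).

[Ol] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.

[PS] A. Pressley, G. Segal, *Loop Groups*, Oxford University Press, 1986.

[Re] M. Rees, *An alternative approach to the ergodic theory of measured foliations on surfaces*, Ergodic Theory Dynam. Systems 1 (1981).

[Sh] B. Sharp, *Low-energy α-harmonic maps into the round sphere*, arXiv:2402.02875.

[Tr1] M. Traizet, *Construction of constant mean curvature n-noids using the DPW method*, arXiv:1709.00924.

[Tr2] M. Traizet, *Opening nodes in the DPW method: co-planar case*, arXiv:2008.07461.
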